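\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Perc}{\mathbf P}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\sE}{\mathsf E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}

\title{Reinforced random walks on general graphs:\\ recurrence from percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

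\begin{document}
\maketitle

\begin{abstract}
We study the linearly edge-reinforced random walk with initial weight \(a\) on
an arbitrary locally finite graph. Angel, Crawford and Kozma and,
independently, Sabot and Tarr\`es showed that the walk is recurrent for small
\(a\) if the degrees are bounded. We replace this hypothesis by one on the
critical probability \(\pc\) of bond percolation. There is a universal constant
\(c>0\) such that the walk is recurrent whenever
\[
  a<c\,\frac{\pc}{1-\pc}.
\]
On trees this is sharp up to the value of \(c\). In particular, every graph
with \(\pc>0\) has a recurrent phase, and on every graph with \(\pc=1\) the
walk is recurrent for all \(a\). These two consequences also hold for the
vertex-reinforced jump process.
\end{abstract}

\noindent\textbf{MSC:} 60K35, 60K37, 82B43.\\
\textbf{Keywords:} edge-reinforced random walk, vertex-reinforced jump
process, percolation, spherical model, arboreal gas, scale-free networks.

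\section{Introduction}

The edge-reinforced random walk (ERRW) of Coppersmith and
Diaconis~\cite{CD} starts with weight \(a>0\) on every edge of a graph. It
chooses each step with probability proportional to the current weights, and it
adds one to the weight of the edge it crosses. Small values of \(a\) therefore
mean strong reinforcement. Sabot and Tarr\`es~\cite{ST} showed that the ERRW is
a vertex-reinforced jump process (VRJP)~\cite{DV} with independent random
weights. They also identified the VRJP with a random walk in an environment
given by the supersymmetric hyperbolic sigma model of~\cite{DSZ}.

The basic question is on which graphs reinforcement forces recurrence. For
trees the answer is known. Pemantle~\cite{Pem} found a phase transition in
\(a\), and Lyons and Pemantle~\cite{LPem} showed that its location depends only
on the branching number. The branching number is also the reciprocal of the
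critical probability \(\pc\) of bond percolation~\cite{Lyons}. Thus a tree has
a recurrent phase if and only if \(\pc>0\), and it has a transient phase if and
only if \(\pc<1\).

For graphs with cycles, recurrence at small \(a\) was a long-standing problem;
see the survey~\cite{Kozma}. It was solved for graphs of bounded degree by
Angel, Crawford and Kozma~\cite[Theorem~1]{ACK}, and by Sabot and
Tarr\`es~\cite{ST}, who built on work of Disertori and Spencer~\cite{DS}.
Collevecchio and Zeng~\cite{CZ} later gave a proof by fractional moments. All
three arguments bound the contribution of a single path and then sum over
paths, so they need the number of paths to grow at most exponentially. Some
restriction on the graph is necessary, as trees with infinite branching number
show. The case of trees suggests two questions which, to our knowledge, have
been open for general graphs. Is \(\pc>0\) enough for a recurrent phase,
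whatever the degrees? Does \(\pc=1\) force recurrence for every \(a\)? We
answer both in the affirmative.

Later work has followed other directions. Transience at weak reinforcement
holds on nonamenable graphs of bounded degree~\cite{ACK} and on \(\Z^d\) for
\(d\ge3\)~\cite{ST,DST}. On \(\Z^2\) both processes are recurrent for all
weights~\cite{MR09,SZ,Sabot,KP}; see also~\cite{WZ} on exponential decay in
this case. Poudevigne-Auboiron~\cite{Pou} proved that recurrence is monotone in
the weights, and deduced that both processes are recurrent on every recurrent
graph.

These results do not apply to transient graphs on which paths are abundant but
overlap so heavily that \(\pc>0\). Spatial scale-free networks provide natural
examples. In the age-dependent random connection model~\cite{GGLM}, the degrees
can have infinite variance, so that even the expected number of paths of length
two is infinite, while the geometry keeps \(\pc\) positive~\cite{GLM}.

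For several other models, percolation is known to control the phase transition
on all graphs. For the Ising and Potts models this follows from the
random-cluster representation. Jahnel, L\"uchtrath and M\"onch~\cite{JLM}
recently showed that \(\pc=0\) forces the critical rate of the contact process
to vanish. For reinforced walks no such comparison is apparent. The environment
is a strongly dependent field with a continuous symmetry, and all its
conductances are positive, so that no edge is ever closed.

Our result is that such a comparison holds nevertheless. The ERRW is recurrent
as soon as percolation with parameter
\[
  p=\frac{C_0a}{1+C_0a}
\]
has no infinite cluster, where \(C_0\) is a universal constant. The weights may
depend on the edge, and there is a corresponding statement for the VRJP. Both
follow from an inequality which bounds a fractional moment of the environment
by a connection probability, on every finite weighted graph.

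The difficulty is that the comparison cannot be made one edge at a time.
Suppose that an edge lies in series with a much weaker connection, and that
this route competes with a stronger one. Contracting the edge then gains almost
nothing, whereas deleting it removes the route. A random choice between
contraction and deletion can thus be harmful, even if deletion is very
unlikely. Summing over paths avoids this problem, but it counts overlapping
routes many times.

We pass instead through the spherical model with one constraint per vertex,
whose magnetisation solves a fixed point equation for effective resistances. We
maximise the ratio of the fractional moment to a power of this magnetisation,
over all vertices and over all larger weights. At a maximum, each partial
derivative of the logarithm of the first quantity is bounded by that of the
second. The former controls the square of an electrical current, and a weighted
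sum of the latter is bounded by a constant. Unless the magnetisation is already
of order one, the two estimates leave too little current to form a unit flow.
Finally, the spherical model is compared with percolation by means of the
integral formula for random forests of Bauerschmidt, Crawford, Helmuth and
Swan~\cite{BCHS}.

Several ingredients have predecessors. The change of variables in
Section~\ref{sec:two} is that of Sabot, Tarr\`es and Zeng~\cite{STZ,SZ}. The
reduction of an edge perturbation to two vertices is due to
Poudevigne-Auboiron~\cite{Pou}, and our derivative bound is a quantitative form
of a special case of that monotonicity theorem. Ward identities were combined
with Thomson's principle in~\cite{DSZ}. Comparing two models through their
derivatives goes back to Aizenman and Grimmett~\cite{AG}. Gaussian fields of
bounded variance were used, by different arguments, to prove \(\pc<1\)
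in~\cite{DGRSY,EST}.

Section~\ref{sec:model} contains the definitions, the main results and the
three facts that we quote from the literature. Section~\ref{sec:two} describes
the environment as seen from two vertices, and Section~\ref{sec:edge} estimates
its response to a change of one weight. The spherical model is analysed in
Section~\ref{sec:sph}. It is compared with the environment in
Section~\ref{sec:max} and with percolation in Section~\ref{sec:perc}. In
Section~\ref{sec:limit} we pass to infinite graphs and prove
Theorem~\ref{thm:A}.

\section{Model and result}\label{sec:model}

Let \(G=(V,E)\) be an infinite, connected, locally finite graph, and fix
\(o\in V\). The \emph{ERRW} with initial weights \(a_e>0\) starts at \(o\). At
each step it crosses an edge \(e\) at its current position, chosen with
probability proportional to \(a_e\) plus the number of earlier crossings of
\(e\) in either direction. The \emph{VRJP} with weights \(W_e>0\) starts at
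\(o\) and moves in continuous time. When it is at \(x\), it crosses
\(e=\{x,y\}\) at rate \(W_eL_y\), where \(L_y\) is one plus the time spent at
\(y\) so far. We only consider its sequence of jumps.

Either walk is called \emph{recurrent} if it almost surely visits every vertex
infinitely often, and \emph{positive recurrent} if its law is a mixture of
positive recurrent Markov chains. For \(p=(p_e)\) we write \(\Perc_p\) for bond
percolation in which the edges are open independently with probabilities
\(p_e\). The critical value for constant \(p\) is denoted by \(\pc\).

\begin{mainthm}\label{thm:A}
There is a universal constant \(C_0\) with the following property. Define
\(p=(p_e)\) by
\[
  \frac{p_e}{1-p_e}=
  \begin{cases}
    C_0\,a_e&\text{for the ERRW},\\[2pt]
    C_0\,\bigl(W_e+W_e^{1/16}\bigr)&\text{for the VRJP}.
  \end{cases}
\]
\begin{enumerate}[label=(\roman*)]
\item If the open cluster of \(o\) is \(\Perc_p\)-almost surely finite, then
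  the walk is recurrent.
\item If the weights are bounded and the number of open edges in the cluster of
  \(o\) has finite mean under \(\Perc_p\), then the walk is positive recurrent.
\end{enumerate}
\end{mainthm}

\begin{corollary}\label{cor:const}
Suppose that the weights are constant. The ERRW is recurrent if
\(C_0a<\pc/(1-\pc)\). Both walks are recurrent for all sufficiently small
weights if \(\pc>0\), and for all weights if \(\pc=1\).
\end{corollary}

If the degrees are at most \(\Delta\), then part~(ii) applies when
\(C_0a<1/\Delta\), and we recover the positive recurrence proved
in~\cite{ACK,ST}. We have not tried to make \(C_0\) small.

\begin{remark}[Sharpness]\label{rem:trees}
Put
\[
  \varrho(a)=\frac{\Gamma(\frac a2+\frac14)^2}
                  {\Gamma(\frac a2)\,\Gamma(\frac a2+\frac12)}\in(0,1).
\]
On a tree, the ERRW is recurrent if \(\varrho(a)<\pc\) and transient if
\(\varrho(a)>\pc\); see~\cite{Pem,LPem}. We have \(\varrho(a)\asymp a\) as
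\(a\to0\), and \(1-\varrho(a)\asymp1/a\) as \(a\to\infty\). Hence the critical
weight of a tree lies between two universal multiples of \(\pc/(1-\pc)\). The
bound for the ERRW in Corollary~\ref{cor:const} is therefore optimal up to the
constant, at strong as well as at weak reinforcement. There is no converse on
general graphs, since \(\Z^2\) has \(\pc=1/2\) and no transient phase.
\end{remark}

\begin{remark}[Scale-free networks]
Consider the age-dependent random connection model with degree exponent
\(1+1/\gamma\) and profile exponent \(\delta>1\). Gracar, L\"uchtrath and
M\"orters~\cite{GLM} proved that \(\pc>0\) almost surely if
\(\gamma<\delta/(\delta+1)\). By Corollary~\ref{cor:const}, both walks then
have a recurrent phase on the infinite component, when there is one. This range
includes degree distributions of infinite variance. For \(\delta<2\), simple
random walk on the same component is transient~\cite{GHMM}.
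\end{remark}

Until Section~\ref{sec:limit} we work on a finite connected graph
\(\sG=(\sV,\sE)\) with at least two vertices and with weights \(W_e>0\).
Parallel edges are allowed, but loops are not. We write \(W_{xy}\) for the
total weight of the edges joining \(x\) and \(y\). Every edge has a fixed
orientation. In expressions involving an edge \(e\), its endpoints are called
\(x\) and \(y\), and \(\nabla_ef=f_x-f_y\). We use the standard facts on
electrical networks in~\cite[Chapters~2 and~4]{LP} without further comment.

For \(u\in\R^{\sV}\), put
\[
  \psi_z=\exp(u_z),\qquad c_e(u)=W_e\psi_x\psi_y,\qquad
  D(u)=\sum_T\prod_{e\in T}c_e(u),
\]
where \(T\) runs over the spanning trees of \(\sG\). For a root \(o\in\sV\) and
\(\sigma\in\{\frac12,\frac32\}\), define a measure on \(\{u:u_o=0\}\) by
\begin{equation}\label{eq:mu}
  \mu^o_\sigma(\mathrm du)=
  \exp\Bigl(-\sum_eW_e(\cosh\nabla_eu-1)\Bigr)
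  \Bigl(D(u)\prod_{z\in\sV}\psi_z^{-2}\Bigr)^{\sigma}
  \prod_{z\ne o}\frac{\mathrm du_z}{\sqrt{2\pi}}.
\end{equation}
The density decays doubly exponentially. All positive and negative moments of
\(\psi\) are therefore finite, and they are continuous in \(W\). We quote the
following results.
\begin{enumerate}[label=(F\arabic*)]
\item The measure \(\mu^o_{1/2}\) is a probability measure. The VRJP on \(\sG\)
  started at \(o\) has the law of the random walk with conductances \(c(u)\),
  where \(u\) is sampled from \(\mu^o_{1/2}\); see~\cite[Theorem~2]{ST}
  and~\cite{STZ}.
\item The ERRW on \(G\) has the law of the VRJP whose weights \(W_e\) are
  independent and Gamma distributed, with shape \(a_e\) and rate one;
  see~\cite[Theorem~1]{ST}.
\item The \emph{arboreal gas} on \(\sG\) gives each acyclic edge set \(S\) a
  probability proportional to \(\prod_{e\in S}W_e\). The probability that \(v\)
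  and \(o\) lie in the same tree is the mean of \(\psi_v\) under the
  normalisation of \(\mu^o_{3/2}\); see~\cite[Sections~1.1 and~2]{BCHS}.
\end{enumerate}
We write \(\EE^o\) for expectation under \(\mu^o_{1/2}\), and set
\[
  F_v=F_v(W):=\EE^o\bigl[\psi_v^{1/4}\bigr].
\]
Let \(c_0>0\) be the probability that a Gamma variable with shape \(1/4\) and
rate \(1/2\) exceeds one, and put
\begin{equation}\label{eq:J}
  K:=(64/c_0)^2,\qquad \cJ(w):=K\bigl(w+w^{1/16}\bigr),\qquad C_0:=85K.
\end{equation}
Theorem~\ref{thm:A} will be deduced from the following inequality.

\begin{mainthm}\label{thm:B}
Let \(\sG\) be a finite connected graph with weights \(W_e>0\), and define
\(p\) by \(p_e/(1-p_e)=5\cJ(W_e)\). Then, for all \(o,v\in\sV\),
\[
  \EE^o\bigl[\psi_v^{1/4}\bigr]\le4\,\Perc_p(o\leftrightarrow v)^4 .
\]
\end{mainthm}

\section{Two-vertex calculus}\label{sec:two}

The function \(D\prod_z\psi_z^{-2}\) is homogeneous of degree \(-2\) in
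\(\psi\). Shifting \(u\) by a constant therefore gives the change of root
formula
\begin{equation}\label{eq:root}
  \EE^{o}[\Phi]=\EE^{x}\bigl[\psi_o\,\Phi\bigr],\qquad x\in\sV,
\end{equation}
for every \(\Phi\ge0\) which is invariant under such shifts. In particular,
\(\EE^o[\psi_v]=1\), and \(F_v\le1\) by Jensen's inequality.

Fix distinct vertices \(x\) and \(y\), and let \(U=\sV\setminus\{x,y\}\). For
\(b\in\R^U\), let \(H_b\) be the matrix indexed by \(U\) with diagonal \(b\)
and off-diagonal entries \(-W_{zz'}\). Let \(\mathcal B\) be the set of \(b\)
for which \(H_b\) is positive definite. For \(b\in\mathcal B\), define
\(\alpha^x,\alpha^y\in\R^{\sV}\) and \(\lambda\) by
\begin{gather*}
  \alpha^x|_U=H_b^{-1}W_{Ux},\qquad \alpha^y|_U=H_b^{-1}W_{Uy},\qquad
  \alpha^x_x=\alpha^y_y=1,\qquad \alpha^x_y=\alpha^y_x=0,\\
  \lambda=W_{xy}+W_{xU}H_b^{-1}W_{Uy}.
\end{gather*}
The off-diagonal entries of \(H_b\) are nonpositive. Hence the entries of
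\(H_b^{-1}\) are nonnegative, and they are positive within each component of
the graph induced on \(U\). Since \(\sG\) is connected, it follows that
\[
  \alpha^x,\alpha^y\ge0,\qquad \alpha^x+\alpha^y>0,\qquad
  \lambda\ge W_{xy},\qquad\lambda>0 .
\]
Given \(u\in\R^{\sV}\), put
\[
  b_z=\sum_{z'\in\sV}W_{zz'}\frac{\psi_{z'}}{\psi_z}\quad(z\in\sV),\qquad
  b=(b_z)_{z\in U},\qquad t=u_y-u_x .
\]

\begin{lemma}\label{lem:two}
With this notation, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item We have \(b\in\mathcal B\) and \(\psi=\psi_x\alpha^x+\psi_y\alpha^y\). In
  the network \(c(u)\), the voltage with values \(1\) at \(x\) and \(0\) at
  \(y\) is \(\phi=\psi_x\alpha^x/\psi\), and the effective conductance between
  \(x\) and \(y\) is \(\lambda\psi_x\psi_y\).
\item The image of \(\mu^x_\sigma\) under \(u\mapsto(b,t)\) is
  \[
    \rho_\sigma(\mathrm db)\,\lambda^\sigma
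    \exp\bigl(-\sigma t-\lambda(\cosh t-1)\bigr)\frac{\mathrm dt}{\sqrt{2\pi}},
  \]
  where the measure \(\rho_\sigma\) on \(\mathcal B\) does not depend on the
  weights of the edges joining \(x\) and \(y\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\mathcal L\) be the Laplacian of the network \(c(u)\), and let \(\Psi\)
be the diagonal matrix with entries \(\psi_z\), \(z\in U\). Then
\(\mathcal L_{UU}=\Psi H_b\Psi\), so \(H_b\) is positive definite. The
definition of \(b\) says that \(H_b\psi|_U=\psi_xW_{Ux}+\psi_yW_{Uy}\), which
gives the formula for \(\psi\). For \(z\in U\),
\[
  \sum_{z'}W_{zz'}\psi_z\psi_{z'}(\phi_{z'}-\phi_z)
  =\psi_x\psi_z\Bigl(\sum_{z'}W_{zz'}\alpha^x_{z'}-b_z\alpha^x_z\Bigr)=0 .
\]
Thus \(\phi\) is the stated voltage. The current that it sends into \(y\) is
\(\psi_x\psi_y\sum_zW_{yz}\alpha^x_z=\lambda\psi_x\psi_y\). This proves~(i).

For~(ii), let \(u_x=0\). The map \(u\mapsto(b,t)\) is a bijection onto
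\(\mathcal B\times\R\), with inverse given by \(\psi=\alpha^x+e^t\alpha^y\). At
fixed \(t\), the Jacobian matrix of \(u|_U\mapsto b\) is \(-\Psi^{-1}H_b\Psi\).
Hence \(\prod_{z\ne x}\mathrm du_z=\mathrm db\,\mathrm dt/\det H_b\). By the
matrix-tree theorem and a Schur complement, \(D\) is the product of
\(\det\mathcal L_{UU}\) and the effective conductance between \(x\) and \(y\).
Therefore
\[
  D\prod_{z\in\sV}\psi_z^{-2}=\lambda e^{-t}\det H_b .
\]
Finally, \(\sum_eW_e\cosh\nabla_eu=\frac12\sum_{z\in\sV}b_z\), and~(i) gives
\[
  b_x=W_{xU}H_b^{-1}W_{Ux}+\lambda e^{t},\qquad
  b_y=W_{yU}H_b^{-1}W_{Uy}+\lambda e^{-t}.
\]
Consequently \(\sum_eW_e(\cosh\nabla_eu-1)=\lambda(\cosh t-1)+\Xi(b)\), where
\[
  \Xi(b)=\frac12\Bigl(\sum_{z\in U}b_z+W_{xU}H_b^{-1}W_{Ux}
  +W_{yU}H_b^{-1}W_{Uy}\Bigr)+\lambda-\sum_eW_e .
\]
The weight \(W_{xy}\) cancels between the last two terms. The claim follows
with \(\rho_\sigma(\mathrm db)=(2\pi)^{-|U|/2}(\det H_b)^{\sigma-1}
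e^{-\Xi(b)}\dd b\).
\end{proof}

For \(\lambda>0\) we write
\[
  \nu_\lambda(t)=\sqrt{\frac{\lambda}{2\pi}}\,
  \exp\bigl(-\lambda(\cosh t-1)\bigr).
\]
We denote by \(R_v\) the effective resistance between \(v\) and the root \(o\)
in the network \(c(u)\).

\begin{lemma}\label{lem:resistance}
Let \(v\ne o\).
\begin{enumerate}[label=(\roman*)]
\item We have \(\EE^o\bigl[\psi_v^{1/4}\,\1\{\psi_v^2R_v\le1\}\bigr]\ge
  c_0F_v\).
\item We have \(\int\psi_v^{-2}\dd\mu^o_{3/2}=\int(1+5R_v)\dd\mu^o_{3/2}\).
\item Under \(\mu^o_{1/2}\) there is a random variable \(Z\), distributed as
  the square of a standard Gaussian, such that \(1/R_v\le Z\psi_v\) on the
  event \(\{\psi_v\le1/4\}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:two} with \(x=o\) and \(y=v\), and fix \(b\). Then
\(\psi_v=e^t\) and \(R_v=e^{-t}/\lambda\).

For~(i), put \(\zeta=\lambda e^{-t}=(\psi_v^2R_v)^{-1}\). After weighting by
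\(\psi_v^{1/4}\), the density of \(t\) is proportional to
\(\exp(-t/4-\lambda\cosh t)\). The density of \(\zeta\) is then proportional to
\[
  \zeta^{-3/4}\exp(-\zeta/2)\cdot\exp\bigl(-\lambda^2/(2\zeta)\bigr).
\]
This is the Gamma density from the definition of \(c_0\), multiplied by an
increasing function. Hence \(\zeta\ge1\) with probability at least \(c_0\).

For~(ii), put \(w(t)=\exp(-3t/2-\lambda\cosh t)\). Then
\[
  \frac2\lambda\,\bigl(e^{-t}w\bigr)'
  =\Bigl(e^{-2t}-1-\frac{5e^{-t}}{\lambda}\Bigr)w ,
\]
and the left side integrates to zero over \(\R\).

For~(iii), note that \(|t|\) has density \(2\cosh(t/2)\nu_\lambda(t)\) on
\((0,\infty)\). It follows that \(2\sqrt\lambda\sinh(|t|/2)\) is the absolute
value of a standard Gaussian. Let \(Z=2\lambda(\cosh t-1)\) be its square. If
\(e^t\le1/4\), then \(\cosh t-1\ge1\), and \(1/R_v=\lambda\psi_v\le Z\psi_v\).
\end{proof}

\section{Edge derivative estimates}\label{sec:edge}

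The derivative of \(\nu_\lambda\) with respect to \(\lambda\) changes sign. The
next lemma represents it through a positive function.

\begin{lemma}\label{lem:kappa}
For \(\lambda>0\), the function
\[
  \kappa_\lambda(t)=\frac{\cosh(t/2)}{\lambda}
  \int_t^\infty\frac{\sinh(s/2)}{\cosh^2(s/2)}\,\nu_\lambda(s)\dd s
\]
is even, decays doubly exponentially together with its derivatives, and
satisfies
\[
  \frac14\kappa_\lambda-\kappa_\lambda''=\partial_\lambda\nu_\lambda,
  \qquad
  \kappa_\lambda(t)\ge\frac{\nu_\lambda(t)}{2\lambda(1+\lambda\cosh t)} .
\]
\end{lemma}

\begin{proof}
The integrand is odd, so \(\kappa_\lambda\) is even, and the decay is inherited
from \(\nu_\lambda\). Write \(\kappa_\lambda(t)=\cosh(t/2)S(t)\). Then
\[
\begin{aligned}
  \frac14\kappa_\lambda-\kappa_\lambda''
  &=-\frac{\bigl(\cosh^2(t/2)S'\bigr)'}{\cosh(t/2)}
  =\frac{\bigl(\sinh(t/2)\nu_\lambda\bigr)'}{\lambda\cosh(t/2)}\\
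  &=\Bigl(\frac1{2\lambda}-2\sinh^2(t/2)\Bigr)\nu_\lambda
  =\partial_\lambda\nu_\lambda .
\end{aligned}
\]
For \(t\ge0\), substitute \(\cosh^2(s/2)=(1+r)\cosh^2(t/2)\) and use
\(1+r\le e^r\). This gives
\[
\begin{aligned}
  \kappa_\lambda(t)
  &=\frac{\nu_\lambda(t)}{\lambda}\int_0^\infty(1+r)^{-3/2}
   \exp\bigl(-\lambda(1+\cosh t)r\bigr)\dd r\\
  &\ge\frac{\nu_\lambda(t)}{\lambda\bigl(\frac32+\lambda(1+\cosh t)\bigr)},
\end{aligned}
\]
which implies the stated bound.
\end{proof}

For \(v\in\sV\), let \(i=(i_e)\) be the unit current flow from \(v\) to \(o\)
in the network \(c(u)\), with \(i=0\) if \(v=o\).

\begin{proposition}\label{prop:edge}
For every \(v\in\sV\) and \(e\in\sE\), the function \(F_v\) is differentiable
in \(W_e\), and
\begin{align}
  W_e\,\frac{\partial F_v}{\partial W_e}
  &\ge\frac3{32}\,
  \EE^o\left[\frac{\psi_v^{1/4}\,i_e^2}{1+W_e\cosh\nabla_eu}\right],
  \label{eq:derivative}\\
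  \EE^o\bigl[\psi_v^{1/4}\,W_e(\cosh\nabla_eu-1)\bigr]&\le\frac12F_v .
  \label{eq:cosh}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:two} to the endpoints \(x\) and \(y\) of \(e\). For fixed
\(b\), put
\[
  B_z(t)=\alpha^x_ze^{-t/2}+\alpha^y_ze^{t/2}>0,\qquad
  f=B_v^{1/4}B_o^{3/4}.
\]
When \(u_x=0\), we have \(\psi_z=e^{t/2}B_z(t)\). By~\eqref{eq:root} and
Lemma~\ref{lem:two}(ii), every shift-invariant \(\Phi\ge0\) therefore satisfies
\begin{equation}\label{eq:disint}
  \EE^o\bigl[\psi_v^{1/4}\Phi\bigr]
  =\EE^x\bigl[\psi_v^{1/4}\psi_o^{3/4}\Phi\bigr]
  =\int\rho_{1/2}(\mathrm db)\int_\R\Phi\,f\,\nu_\lambda\dd t .
\end{equation}
In particular, \(F_v=\int I(\lambda)\,\rho_{1/2}(\mathrm db)\) with
\(I(\lambda)=\int f\nu_\lambda\dd t\). In this expression \(W_e\) enters only
through \(\lambda\), and \(\lambda-W_e\ge0\) does not depend on \(W_e\).

Put \(\beta_z=B_z'/B_z\) and \(\iota=\beta_v-\beta_o\). Since \(B_z''=B_z/4\),
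we have \(\beta_z'=\frac14-\beta_z^2\), and hence
\[
  \frac{f''}{f}
  =\frac14-\frac14\beta_v^2-\frac34\beta_o^2
   +\Bigl(\frac14\beta_v+\frac34\beta_o\Bigr)^2
  =\frac14-\frac3{16}\,\iota^2 .
\]
Lemma~\ref{lem:kappa} and two integrations by parts give
\begin{equation}\label{eq:Iprime}
  I'(\lambda)=\frac3{16}\int f\iota^2\kappa_\lambda\dd t
  \ge\frac3{32}\int\frac{f\iota^2\,\nu_\lambda}{\lambda(1+\lambda\cosh t)}\dd t
  \ge0 .
\end{equation}
On the other hand, direct differentiation gives
\[
  I'(\lambda)=\frac{I(\lambda)}{2\lambda}-\int f\,(\cosh t-1)\,\nu_\lambda\dd t .
\]
Since \(I'\ge0\) and \(W_e\le\lambda\), this proves~\eqref{eq:cosh}. It also
shows that \(0\le I'\le I/(2\lambda)\). By dominated convergence,
\(\partial F_v/\partial W_e=\int I'(\lambda)\,\rho_{1/2}(\mathrm db)\).

It remains to identify \(\iota\). With \(\phi\) as in Lemma~\ref{lem:two}(i),
we have \(\beta_z=\frac12-\phi_z\), so \(\iota=\phi_o-\phi_v\). A unit current
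from \(x\) to \(y\) has voltage \(\phi/(\lambda\psi_x\psi_y)\). By reciprocity,
the voltage difference that it creates between \(v\) and \(o\) equals the
voltage difference across \(e\) created by a unit current from \(v\) to \(o\).
Multiplying by \(c_e(u)\), we find \(|i_e|=W_e|\iota|/\lambda\). Therefore
\[
  \frac{W_e\,\iota^2}{\lambda(1+\lambda\cosh t)}
  =\frac{i_e^2}{W_e/\lambda+W_e\cosh t}
  \ge\frac{i_e^2}{1+W_e\cosh t}.
\]
Inserting this into~\eqref{eq:Iprime} and using~\eqref{eq:disint}
proves~\eqref{eq:derivative}.
\end{proof}

\section{The spherical model}\label{sec:sph}

Fix couplings \(J_e>0\) on \(\sG\). A \emph{profile} is a vector
\(m\in(0,\infty)^{\sV}\) with \(m_o=1\). Let \(r_z(m)\) be the effective
resistance between \(z\) and \(o\) for the conductances \(J_em_xm_y\). We
consider the equation
\begin{equation}\label{eq:sph}
  m_z^{-2}=1+r_z(m),\qquad z\in\sV .
\end{equation}
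To explain the name, let \(g\) be the Green function of this network, grounded
at \(o\). The matrix with entries \(m_zm_{z'}(1+g(z,z'))\) has an inverse with
off-diagonal entries \(-J_{zz'}\), and~\eqref{eq:sph} says that its diagonal
entries equal one. It is thus the covariance of the spherical model with one
constraint per vertex, which arises as the large-\(N\) limit of the \(O(N)\)
model; see~\cite{Knops,BCD}. We do not use this interpretation.

\begin{lemma}\label{lem:sph}
Equation~\eqref{eq:sph} has a unique solution \(m=m(J)\) among profiles. It has
the following properties.
\begin{enumerate}[label=(\roman*)]
\item If a profile \(m'\) satisfies \((m'_z)^{-2}\le1+r_z(m')\) for all \(z\),
  then \(m'\ge m\).
\item The vector \(m(J)\) is nondecreasing in \(J\).
\item For every edge \(e\), we have
  \(\dfrac{J_e}{1+J_e}\,m_xm_y\le m_x^2\wedge m_y^2\).
\end{enumerate}
\end{lemma}

\begin{proof}
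Put \(T(m)_z=(1+r_z(m))^{-1/2}\). The map \(T\) is continuous, bounded by one,
and nondecreasing by Rayleigh's principle. Let \(d(z)\) be the graph distance
from \(o\), and choose \(0<\varepsilon\le\frac12\wedge\frac14\min_eJ_e\). For
\(m^0_z=\varepsilon^{d(z)}\) and \(z\ne o\), the resistance of a geodesic gives
\[
  1+r_z(m^0)\le1+\frac{2\varepsilon^{1-2d(z)}}{\min_eJ_e}
  \le\varepsilon^{-2d(z)} .
\]
Thus \(T(m^0)\ge m^0\), and the iterates of \(m^0\) increase to a solution
\(m\).

Let \(m'\) be as in~(i), and suppose that \(\theta=\max_zm_z/m'_z\) exceeds
one. Then \(r_z(m')\le\theta^2r_z(m)\) for all \(z\). At a vertex where the
maximum is attained,
\[
  (m'_z)^{-2}\le1+\theta^2r_z(m)<\theta^2m_z^{-2}=(m'_z)^{-2},
\]
which is impossible. This proves~(i) and uniqueness. The solution for larger
couplings satisfies the hypothesis of~(i), which gives~(ii).

The triangle inequality for effective resistance gives
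\(m_x^{-2}\le m_y^{-2}+(J_em_xm_y)^{-1}\). Multiplying by \(m_xm_y\) shows that
\(m_y/m_x\le m_x/m_y+1/J_e\), and hence that \(m_y/m_x\le1+1/J_e\). The same
holds with \(x\) and \(y\) exchanged, and~(iii) follows.
\end{proof}

From now on \(m=m(J)\), \(r_z=r_z(m)\) and \(\bar c_e=J_em_xm_y\). Near a phase
transition, the sum of the logarithmic derivatives of \(m_v\) over all edges
can be arbitrarily large. The following weighted sum is always under control.

\begin{proposition}\label{prop:response}
The vector \(m(J)\) is smooth in \(J\). Fix \(v\ne o\), and let \(h\) be the
voltage in the network \(\bar c\) with \(h_v=1\) and \(h_o=0\). Then the
numbers
\[
  \pi_e:=2\,\frac{\partial\log m_v}{\partial\log J_e}
\]
are nonnegative and satisfy
\[
  \sum_e\pi_e\bigl(m_x^2h_x^2+m_y^2h_y^2\bigr)\le\frac4{r_v}.
\]
\end{proposition}

\begin{proof}
Write \(g_z=g(z,\cdot)\) and
\(\mathcal E(f,f')=\sum_e\bar c_e\nabla_ef\,\nabla_ef'\). Then \(g_z(z)=r_z\),
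\(h=g_v/r_v\), and \(\mathcal E(g_z,f)=f_z\) whenever \(f_o=0\). Moreover,
\(\partial r_z/\partial\log\bar c_e=-\bar c_e(\nabla_eg_z)^2\). For
\(z,z'\ne o\), put
\[
  k_{ze}=m_z^2\,\bar c_e(\nabla_eg_z)^2,\qquad
  Q_{zz'}=\frac12\sum_{e\ni z'}k_{ze}.
\]
The row sums of \(Q\) are at most \(m_z^2r_z=1-m_z^2<1\). Hence
\(\mathcal G=(I-Q)^{-1}=\sum_{n\ge0}Q^n\) exists and has nonnegative entries.

In the variables \(\ell_z=-2\log m_z\), equation~\eqref{eq:sph} reads
\(\ell_z=\log(1+r_z)\), where
\(\log\bar c_e=\log J_e-\frac12(\ell_x+\ell_y)\). Its linearisation is
\[
  \mathrm d\ell_z=\sum_{z'\ne o}Q_{zz'}\dd\ell_{z'}-\sum_ek_{ze}\dd\log J_e .
\]
The implicit function theorem gives smoothness, and it gives
\(\pi_e=\sum_z\mathcal G_{vz}k_{ze}\ge0\). In particular, for \(z\ne o\),
\begin{equation}\label{eq:visits}
  \frac12\sum_{e\ni z}\pi_e=(\mathcal GQ)_{vz}\le\mathcal G_{vz}.
\end{equation}

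We now show that \(h\) is superharmonic for \(Q\). The discrete product rule
gives
\[
  \sum_e\bar c_e(\nabla_eg_z)^2\,\frac{h_x+h_y}2
  =\mathcal E(g_z,g_zh)-\frac12\mathcal E(g_z^2,h)
  =r_zh_z-\frac12r_vh_z^2 ,
\]
where we used \(g_z(v)=r_vh_z\). Since \(h_o=0\), the left side equals
\((Qh)_z/m_z^2\). Therefore
\[
  \bigl((I-Q)h\bigr)_z=m_z^2h_z+\frac12r_vm_z^2h_z^2
  \ge\frac12r_vm_z^2h_z^2 .
\]
Applying \(\mathcal G\) and using~\eqref{eq:visits}, we obtain
\[
  1=h_v\ge\frac{r_v}2\sum_{z\ne o}\mathcal G_{vz}\,m_z^2h_z^2
  \ge\frac{r_v}4\sum_e\pi_e\bigl(m_x^2h_x^2+m_y^2h_y^2\bigr).
  \qedhere
\]
\end{proof}

\section{The maximum principle}\label{sec:max}

For a family of weights \(W\), let \(\cJ(W)\) denote the couplings
\(\cJ(W_e)\), with \(\cJ\) as in~\eqref{eq:J}.

\begin{proposition}\label{prop:max}
For all weights \(W\) and all \(z\in\sV\),
\[
  F_z(W)\le4\,m_z\bigl(\cJ(W)\bigr)^4 .
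\]
\end{proposition}

\begin{proof}
Fix weights \(W^0\), and put \(m_*=\min_zm_z(\cJ(W^0))\) and
\(\varepsilon=m_*^2/(4|\sE|)\). For \(z\in\sV\) and \(W\ge W^0\), consider
\[
  \Theta(z,W)=\log F_z(W)-4\log m_z\bigl(\cJ(W)\bigr)
  -\varepsilon\sum_e\log\frac{W_e}{W^0_e}.
\]
This function is continuous in \(W\). Since \(F_z\le1\), and since
\(m_z\ge m_*\) by Lemma~\ref{lem:sph}(ii), it tends to \(-\infty\) as
\(\max_eW_e\to\infty\). It therefore attains its maximum at some pair
\((v,W)\). Below, all quantities are evaluated at these weights, and
\(J=\cJ(W)\).

If \(m_v^2>1/2\), then \(\Theta(z,W^0)\le\Theta(v,W)\le\log4\) for all \(z\),
which is the claim for \(W^0\). We assume that \(m_v^2\le1/2\), so that
\(v\ne o\), and derive a contradiction.

We first record what the spherical model provides. Let \(h\) and \(\pi_e\) be
as in Proposition~\ref{prop:response}, and put
\[
  q_e=\frac{m_xm_y}{m_v^2}.
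\]
We have \(0\le h\le1\), \(\mathcal E(h,h)=1/r_v\) and
\(m_v^2r_v=1-m_v^2\ge1/2\). Hence
\begin{equation}\label{eq:energy}
  \sum_eJ_eq_e(\nabla_eh)^2=\frac1{m_v^2r_v}\le2 .
\end{equation}
By Lemma~\ref{lem:sph}(iii) and Proposition~\ref{prop:response},
\[
  \sum_e\pi_e\,\frac{J_eq_e}{1+J_e}(h_x+h_y)^2
  \le\frac2{m_v^2}\sum_e\pi_e\bigl(m_x^2h_x^2+m_y^2h_y^2\bigr)
  \le\frac8{m_v^2r_v}\le16 .
\]
Since \(q_e\le m_*^{-2}\), the choice of \(\varepsilon\) now gives
\begin{equation}\label{eq:budget}
  \sum_e(2\pi_e+\varepsilon)\,\frac{J_eq_e}{1+J_e}(h_x+h_y)^2\le33 .
\end{equation}

Next we use maximality. Write
\[
  \tE[X]=\frac{\EE^o[\psi_v^{1/4}X]}{F_v},\qquad
  \xi_e=\frac{\psi_x\psi_y}{\psi_v^2},\qquad
  Y_e=1+W_e\cosh\nabla_eu .
\]
Maximality in the vertex gives \(F_z\le F_v(m_z/m_v)^4\) for every \(z\), and
so \(\sqrt{F_xF_y}\le F_vq_e^2\). We have
\(\psi_v^{1/4}\xi_e^{1/8}=(\psi_x\psi_y)^{1/8}\). The Cauchy--Schwarz
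inequality, together with~\eqref{eq:cosh} for the vertices \(x\) and \(y\),
therefore yields
\begin{equation}\label{eq:ratio}
  \tE\bigl[\xi_e^{1/8}\bigr]\le q_e^2,\qquad
  \tE\bigl[\xi_e^{1/8}Y_e\bigr]\le\Bigl(\frac32+W_e\Bigr)q_e^2 .
\end{equation}
Increasing \(W_e\) cannot increase \(\Theta(v,W)\). Since
\(0\le w\cJ'(w)\le\cJ(w)\), this gives
\(W_e\,\partial\log F_v/\partial W_e\le2\pi_e+\varepsilon\).
By~\eqref{eq:derivative}, the unit current flow \(i\) from \(v\) to \(o\) in
the network \(c(u)\) satisfies
\begin{equation}\label{eq:current}
  \tE\left[\frac{i_e^2}{Y_e}\right]\le\frac{32}3\,(2\pi_e+\varepsilon).
\end{equation}

We test this flow against \(h^2\). Since \(i\) is a unit flow,
\(\sum_ei_e\nabla_e(h^2)=h_v^2-h_o^2=1\). Let
\(\mathcal A=\{\psi_v^2R_v\le1\}\). By Lemma~\ref{lem:resistance}(i),
\begin{equation}\label{eq:flux}
  c_0\le\tE[\1_{\mathcal A}]
  \le\sum_e|\nabla_eh|\,(h_x+h_y)\,\tE\bigl[|i_e|\1_{\mathcal A}\bigr]
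  =\Sigma_1+\Sigma_2 .
\end{equation}
Here \(\Sigma_1\) and \(\Sigma_2\) are the contributions of the events
\(\{\xi_e\le A_e\}\) and \(\{\xi_e>A_e\}\), respectively, where
\(A_e=1\vee W_e^{-1}\). We shall use that
\[
  w_e:=W_eA_e^{15/16}=W_e\vee W_e^{1/16}\le\frac{J_e}K .
\]

To bound \(\Sigma_1\), note that the energy of \(i\) is \(R_v\). On
\(\mathcal A\) we thus have
\[
  \sum_e\frac{i_e^2}{W_e\xi_e}=\psi_v^2R_v\le1 .
\]
By Jensen's inequality and the first bound in~\eqref{eq:ratio},
\[
  W_e\,\tE\bigl[\xi_e\1\{\xi_e\le A_e\}\bigr]
  \le w_e\,\tE\bigl[\xi_e^{1/16}\bigr]\le\frac{J_eq_e}K .
\]
We apply the Cauchy--Schwarz inequality jointly to the sum and the expectation.
With \(h_x+h_y\le2\) and~\eqref{eq:energy}, this gives
\[
  \Sigma_1\le2\Bigl(\frac1K\sum_eJ_eq_e(\nabla_eh)^2\Bigr)^{1/2}
  \le\frac3{\sqrt K}.
\]

To bound \(\Sigma_2\), consider the cases \(W_e\ge1\) and \(W_e<1\) separately
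to see that
\[
  \Bigl(\frac32+W_e\Bigr)A_e^{-1/8}\le\frac52\,w_e(1\wedge w_e)
  \le\frac5K\,\frac{J_e^2}{1+J_e}.
\]
We have \(\1\{\xi_e>A_e\}\le(\xi_e/A_e)^{1/8}\). The Cauchy--Schwarz
inequality, \eqref{eq:current} and the second bound in~\eqref{eq:ratio} give
\[
\begin{aligned}
  \Bigl(\tE\bigl[|i_e|\1\{\xi_e>A_e\}\bigr]\Bigr)^2
  &\le\tE\left[\frac{i_e^2}{Y_e}\right]A_e^{-1/8}\,
     \tE\bigl[\xi_e^{1/8}Y_e\bigr]\\
  &\le\frac{160}{3K}\cdot J_eq_e\cdot
     (2\pi_e+\varepsilon)\frac{J_eq_e}{1+J_e}.
\end{aligned}
\]
We sum over \(e\), apply the Cauchy--Schwarz inequality once more, and
use~\eqref{eq:energy} and~\eqref{eq:budget}. The result is
\[
  \Sigma_2\le\Bigl(\frac{160}{3K}\cdot2\cdot33\Bigr)^{1/2}\le\frac{60}{\sqrt K}.
\]
Thus~\eqref{eq:flux} implies \(c_0\le63/\sqrt K\), which contradicts
\(\sqrt K=64/c_0\).
\end{proof}

\section{From the spherical model to percolation}\label{sec:perc}

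We now use the measure~\eqref{eq:mu} with \(\sigma=3/2\). The identity in
Lemma~\ref{lem:resistance}(ii) involves the moment of order \(-2\), and
Thomson's principle bounds its right side in terms of moments of the same
order.

\begin{proposition}\label{prop:perc}
Let \(J_e>0\), and define \(p\) by \(p_e/(1-p_e)=5J_e\). Then
\[
  m_v(J)\le\Perc_p(o\leftrightarrow v),\qquad v\in\sV .
\]
\end{proposition}

\begin{proof}
Let \(\widehat\EE\) denote expectation under the normalisation of
\(\mu^o_{3/2}\) with weights \(W_e=5J_e\). Consider the profile
\(m'_z=\widehat\EE[\psi_z^{-2}]^{-1/2}\). Let \(z\ne o\), and let \(\theta\) be
a deterministic unit flow from \(z\) to \(o\). By
Lemma~\ref{lem:resistance}(ii), Thomson's principle and the Cauchy--Schwarz
inequality,
\[
  (m'_z)^{-2}=1+5\,\widehat\EE[R_z]
  \le1+\sum_e\frac{\theta_e^2}{J_e}\,
     \widehat\EE\left[\frac1{\psi_x\psi_y}\right]
  \le1+\sum_e\frac{\theta_e^2}{J_em'_xm'_y}.
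\]
Minimising over \(\theta\) gives \((m'_z)^{-2}\le1+r_z(m')\). By
Lemma~\ref{lem:sph}(i) and Jensen's inequality,
\[
  m_v(J)\le m'_v\le\widehat\EE[\psi_v].
\]
By~(F3), the right side is the probability that the arboreal gas with weights
\(5J\) connects \(v\) to \(o\). Given all other edges, this model contains
\(e\) with probability either \(0\) or \(5J_e/(1+5J_e)=p_e\). It is therefore
stochastically dominated by \(\Perc_p\), and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Combine Proposition~\ref{prop:max} with Proposition~\ref{prop:perc} for
\(J=\cJ(W)\).
\end{proof}

\section{From finite to infinite graphs}\label{sec:limit}

We return to the infinite graph \(G\) and treat both walks together. For the
VRJP, let \(W\) be the given weights. For the ERRW, let \(W\) be the
independent Gamma weights of~(F2). By log-convexity of the Gamma function,
these satisfy
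\begin{equation}\label{eq:gamma}
  \EE\bigl[W_e^s\bigr]=a_e\,\frac{\Gamma(a_e+s)}{\Gamma(a_e+1)}
  \le a_e\Gamma(s)\le\frac{a_e}s,\qquad 0<s\le1 .
\end{equation}

Let \(p\) be as in Theorem~\ref{thm:A}, and define \(p(W)\) by
\(p_e(W)/(1-p_e(W))=5\cJ(W_e)\). For the VRJP we have \(p_e(W)\le p_e\). For
the ERRW, \eqref{eq:gamma} gives \(\EE[5\cJ(W_e)]\le85Ka_e=C_0a_e\), and so
\(\EE[p_e(W)]\le p_e\) by concavity of \(w\mapsto w/(1+w)\). The weights are
independent. In both cases, therefore,
\begin{equation}\label{eq:anneal}
  \EE\bigl[\Perc_{p(W)}(\mathcal D)\bigr]\le\Perc_p(\mathcal D)
  \qquad\text{for every increasing event }\mathcal D .
\end{equation}

Let \(V_n\) be the ball of radius \(n\) around \(o\). Let \(G_n\) be the finite
graph obtained by identifying \(V\setminus V_n\) to one vertex \(\partial_n\)
and deleting loops. Given \(W\), sample \(u^{(n)}\) from \(\mu^o_{1/2}\) on
\(G_n\), and regard it as a function on \(V\) which is constant outside
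\(V_n\). We write \(\psi^{(n)}\) and \(c^{(n)}\) for the associated field and
conductances. By~(F1) and~(F2), until it leaves \(V_n\), the reinforced walk on
\(G\) has the law of the random walk in the environment \(c^{(n)}\).

The existence of an environment on \(G\) is known~\cite{MR07,SZ}. We include
the short argument because we need it as a limit of the \(c^{(n)}\).

\begin{lemma}\label{lem:limit}
The sequence \((W,u^{(n)})\) is tight in \((0,\infty)^E\times\R^V\). If
\((W,u)\) is a subsequential limit in law, then the reinforced walk on \(G\)
has the law of the random walk with conductances \(c_e=W_e\exp(u_x+u_y)\).
\end{lemma}

\begin{proof}
By~\eqref{eq:cosh} with \(v=o\), we have
\(\EE[W_e(\cosh\nabla_eu^{(n)}-1)]\le1/2\) for all \(e\) and \(n\). Since
\(u^{(n)}_o=0\) and \(G\) is connected, this gives tightness. The probability
that the walk in a given environment follows a fixed finite path is a bounded
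continuous function of finitely many coordinates. For all large \(n\), its mean
under the law of \((W,u^{(n)})\) is the probability that the reinforced walk
follows this path. The same is then true in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let \(c\) be a limiting environment as in Lemma~\ref{lem:limit}. Put
\(\delta_n=\Perc_p(o\leftrightarrow V\setminus V_n)\). Under either hypothesis
of the theorem, \(\delta_n\to0\).

For~(i), Theorem~\ref{thm:B} and~\eqref{eq:anneal} give
\[
  \EE\Bigl[\bigl(\psi^{(n)}_{\partial_n}\bigr)^{1/4}\Bigr]\le4\delta_n .
\]
Thus \(\psi^{(n)}_{\partial_n}\to0\) in probability. By
Lemma~\ref{lem:resistance}(iii), the effective conductance \(\mathcal C_n\)
between \(o\) and \(\partial_n\) in the network \(c^{(n)}\) also tends to zero
in probability. The probability that the reinforced walk leaves \(V_n\) before
it returns to \(o\) is
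\[
  \EE\left[\frac{\mathcal C_n}{\sum_{e\ni o}c^{(n)}_e}\right].
\]
The ratio is at most one, and the reciprocal of its denominator is tight by
Lemma~\ref{lem:limit}. Hence this probability tends to zero. It is also the
mean of the corresponding probability in the environment \(c\), which decreases
to the probability of never returning to \(o\). Therefore the network \(c\) is
almost surely recurrent. Its random walk is irreducible, and so it visits every
vertex infinitely often.

For~(ii), let \(\{o\leftrightarrow e\}\) be the event that \(o\) is connected
to an endpoint of \(e\). This event does not depend on the state of \(e\). If
both endpoints of \(e\) lie in \(V_n\), then the Cauchy--Schwarz inequality and
Theorem~\ref{thm:B} give
\[
  \EE\Bigl[\bigl(c^{(n)}_e\bigr)^{1/8}\Bigm|W\Bigr]
  \le W_e^{1/8}\sqrt{F_xF_y}
  \le4W_e^{1/8}\,\Perc_{p(W)}(o\leftrightarrow e\text{ in }G_n).
\]
The last probability is independent of \(W_e\). By~\eqref{eq:anneal}, its mean
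is at most \(\Perc_p(o\leftrightarrow e)+\delta_n\). Fatou's lemma yields
\[
  \EE\bigl[c_e^{1/8}\bigr]
  \le4\,\EE\bigl[W_e^{1/8}\bigr]\,\Perc_p(o\leftrightarrow e).
\]
Since the given weights are bounded, there is \(C<\infty\) with
\(\EE[W_e^{1/8}]\le Cp_e\) for all \(e\). For the ERRW this follows
from~\eqref{eq:gamma}, and for the VRJP from \(w^{1/8}\le w+w^{1/16}\). The sum
\(\sum_ep_e\Perc_p(o\leftrightarrow e)\) is the expected number of open edges
in the cluster of \(o\), which is finite by assumption. Hence
\(\sum_ec_e^{1/8}<\infty\) almost surely. It follows that \(\sum_ec_e<\infty\)
almost surely, and the random walk with conductances \(c\) is positive
recurrent.
\end{proof}

\begin{remark}[Sharp parameters]
The exponent \(1/16\) for the VRJP comes from the proof, and we do not expect
it to be optimal. On a regular tree the transition occurs where
\(\int\nu_W\dd t=\pc\), see~\cite{BS}, and this integral has order
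\(\sqrt W\log(1/W)\) as \(W\to0\). We do not know whether
Theorem~\ref{thm:A}(i) holds with \(p_e=\varrho(a_e)\) for the ERRW and with
\(p_e=\int\nu_{W_e}\dd t\) for the VRJP. This would mean that trees have the
smallest critical weight among all graphs with a given percolation threshold.
For the ERRW, Corollary~\ref{cor:const} and Remark~\ref{rem:trees} establish
this up to a universal factor.
\end{remark}

\end{document}
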